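\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corl}[equation]{Corollary}
\newtheorem{ques}[equation]{Question}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\renewcommand{\thesubsection}{\arabic{section}.\Alph{subsection}}

\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\emphd}[1]{\textbf{#1}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
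\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Independent Sets in Algebraic Hypergraphs over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study arbitrary sets of vertices in algebraic hypergraphs over finite fields. Let $E\subseteq X_1\times\dots\times X_t$, $t\geq3$, be a variety that projects dominantly onto any $t-1$ factors. We prove a dichotomy that holds in all dimensions and characteristics: either $E$ is quasirandom, with a power saving, relative to a bounded definable partition, or its edges satisfy a linear equation in a commutative algebraic group of positive dimension. This is an Elekes--Szab\'o theorem for dense sets, and a general form of Tao's dichotomy for expanding polynomials. In the first case, for smooth $E$, every independent set is almost contained in one of boundedly many definable independent sets. In both cases we prove a transference principle for arbitrary subsets of the image of a random polynomial map of bounded degree. The dimension it requires is within a factor of two of the optimum.
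\end{abstract}

\maketitle

\section{Introduction}

A \emph{transference principle} says that an extremal statement about a dense structure remains true inside most of its sparse substructures. For random subsets of finite sets, such principles were proved by Conlon and Gowers \cite{CG} and by Schacht \cite{Sch}, and then by the method of hypergraph containers \cite{BMS,ST}. Bernshteyn, Delcourt, and Tserunyan found a counterpart in algebraic geometry, where size is measured by dimension and a random set is replaced by the image of a generic map. Let us view $E\subseteq(\F^n)^t$ as a $t$-uniform hypergraph, call $I$ \emphd{independent} if $E\cap I^t=\varnothing$, and write $E[f]$ for the pullback of $E$ along a map $f\colon\F^k\to\F^n$.

\begin{theo}[{Bernshteyn--Delcourt--Tserunyan \cite[Theorem 2.7]{BDT}}]\label{theo:BDT}
Let $\F$ be algebraically closed and let $E\subseteq(\F^n)^t$ be irreducible and definable. Suppose that the projection of $E$ onto any $s\geq1$ factors has codimension at most $(s-1)r$. If $k\geq r+1$ and $d\geq t-1$, then, for a generic polynomial map $f\colon\F^k\to\F^n$ of degree at most $d$, all definable $E[f]$-independent sets have dimension less than $k$.
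\end{theo}

A definable subset of $\F^n$ is either negligible or almost everything, which makes the dense case of Theorem~\ref{theo:BDT} easy. The paper \cite{BDT} ends by asking for versions over the reals and over finite fields, where sets can have intermediate density. The goal set there is the inequality $\alpha(E[f])\leq\alpha(E)$ between independence ratios.

We take up the problem over finite fields, and we allow \emph{arbitrary} sets of vertices. Now the dense case is already substantial. Roth's theorem, its nonlinear variants \cite{BC,Pel}, and Gowers's theorem on product-free sets \cite{Gow08} each concern a particular algebraic hypergraph. The closest general result is the following.

\begin{theo}[{Tao \cite[Theorem 1]{Tao}}]\label{theo:Tao}
For each $d$ there is $C$ with the following property. If $\F_q$ has characteristic at least $C$ and $P\in\F_q[x,y]$ has degree at most $d$, then either $P$ has the form $Q(F(x)+G(y))$ or $Q(F(x)G(y))$ for polynomials $Q$, $F$, $G$, or else $|P(A,B)|\geq q/C$ whenever $|A||B|\geq Cq^{2-1/8}$.
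\end{theo}

Tao's argument is one-dimensional, and he left the case of more variables open. The algebraic regularity lemmas \cite{Tao,PS,CL} hold in every dimension, but they say nothing about a relation of density $O(1/q)$, such as an equation. Hrushovski observed that Tao's argument is related to the group configuration (see \cite{DT}). The Elekes--Szab\'o theorem and its extensions \cite{ES,BB,CPS} do detect groups in every dimension, but they concern sets in general position in characteristic zero and rest on incidence bounds. So there are two things to ask.

\begin{ques}\label{ques:main}
Which algebraic hypergraphs over finite fields have large independent sets other than the definable ones? When does a random subvariety of bounded degree inherit the extremal properties of the ambient hypergraph, for all of its subsets?
\end{ques}

We work under the Elekes--Szab\'o hypothesis that any $t-1$ vertices of an edge can be chosen freely. Our main result, Theorem~\ref{theo:main}, says that commutative algebraic groups are the only obstruction to regularity with respect to a bounded definable partition. It holds for all $t\geq3$, in all dimensions and characteristics. Theorem~\ref{theo:inverse} describes what happens when a group is present. Theorem~\ref{theo:transfer} is a transference principle for $k\geq2r$. It gives $\alpha(E[f])=\alpha(E)+o(1)$ when $E$ is smooth and no group is present, and a supersaturated form of the inequality in general. We do not reach the range $k\geq r+1$ of Theorem~\ref{theo:BDT} unless $r\leq1$; see Section~\ref{sec:further}.

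The main tool is Theorem~\ref{theo:zigzag}, which replaces the edges of an algebraic bipartite graph by long walks while almost preserving the edge density between any two sets. That long walks fill out an equivalence relation is a theme of Hrushovski's work \cite{Hru}. Walks of this kind, and abelian embeddings as the obstruction to mixing, also appear in the work of Bhangale, Khot, and Minzer \cite{BKM} on product spaces. We apply Theorem~\ref{theo:zigzag} until the dimension stops growing and then obtain a group from a theorem of Chernikov, Peterzil, and Starchenko \cite{CPS}. The transference proof combines Theorem~\ref{theo:inverse} with the densification of Conlon, Fox, and Zhao \cite{CFZ}, the dense model argument of \cite{GT,Gow10,RTTV}, and a matrix used to refute random constraint satisfaction problems \cite{AOW,AGK}.

\section{Main definitions and results}

\subsection{Basic notation and conventions}

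\subsubsection*{Averages}
We write $[m]=\{1,\dots,m\}$ and $z_+=\max\{z,0\}$. The symbol $\E$ denotes the uniform average over a finite set, and $\E[h\mid\cP]$ is obtained by averaging $h$ on each cell of a partition $\cP$. A complex-valued function is \emphd{$1$-bounded} if its modulus is at most $1$.

\subsubsection*{Varieties}
Varieties are reduced, geometrically irreducible, and quasi-projective. The varieties of vertices, denoted $X$ or $X_i$, lie in affine spaces and have positive dimension. A constructible set has \emphd{complexity} at most $M$ if it is described by at most $M$ polynomials of degree at most $M$ in at most $M$ variables. For objects over $\overline{\F}_q$ we also require the coefficients to lie in an extension of $\F_q$ of degree at most $M$. The complexity of a group includes that of its operations.

\subsubsection*{Definable sets}
A subset of $\F_q^n$ is \emphd{definable with complexity at most $C$} if it is defined in $\F_q$ by a formula of length at most $C$ in the language of rings, with parameters.

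\subsection{Resonance}

An \emphd{algebraic hypergraph} is a variety $E\subseteq X_1\times\dots\times X_t$ over $\F_q$ with $t\geq3$. A bound on its complexity includes the $X_i$. We call $E$ \emphd{nondegenerate} if its projection onto any $t-1$ factors is dominant. For example, an absolutely irreducible polynomial equation in which all $t$ variables occur is nondegenerate. For functions $h_i$ on $X_i(\F_q)$, put
\[
\Lambda_E(h_1,\dots,h_t)=\E_{x\in E(\F_q)}\,h_1(x_1)\cdots h_t(x_t).
\]

\begin{defn}\label{defn:relation}
An \emphd{abelian relation} on $E$ consists of a connected commutative algebraic group $G$, dense open sets $X_i^\circ\subseteq X_i$, and irreducible closed sets $\Phi_i\subseteq X_i^\circ\times G$, all over the algebraic closure of the base field, such that:
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} $\Phi_i\to X_i^\circ$ is finite and surjective, and the fibers of $\Phi_i\to G$ have dimension at most $\dim X_i-\dim G$;
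\item\label{R2} every geometric point $x$ of $E\cap\prod_iX_i^\circ$ satisfies $0\in\Phi_1(x_1)+\dots+\Phi_t(x_t)$.
\end{enumerate}
Here $\Phi_i(x_i)\subseteq G$ is the finite fiber over $x_i$. We say that $E$ is \emphd{resonant} if it has an abelian relation with $\dim G\geq1$.
\end{defn}

Thus $\Phi_i$ is a dominant multivalued map from $X_i$ to $G$. The equations $x_1+x_2=x_3$ and $x_1x_2=x_3$ are resonant. So is multiplication in $\mathrm{GL}_n$, because of the determinant. The group may have smaller dimension than the $X_i$.

Suppose that the relation has bounded complexity. Then there is a bounded $N$ such that $\Phi_i(x)\subseteq G(\F_{q^N})$ for all $x\in X_i^\circ\cap X_i(\F_q)$. Fix a bounded list of functions $\phi$ on this set whose values at each $x$ exhaust $\Phi_i(x)$, and call them the \emphd{branches} of $\Phi_i$. A \emphd{phase} on $X_i$ is a function $\chi\circ\phi$, extended by zero, where $\phi$ is a branch and $\chi$ is a character of $G(\F_{q^N})$. By \ref{R1}, each fiber of a branch has density $O(q^{-\dim G})$. Hence, for $1$-bounded $h$, orthogonality of characters gives
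\begin{equation}\label{eq:parseval}
\E_\chi\bigl|\E\,h\cdot(\chi\circ\phi)\bigr|^2=O(q^{-\dim G})\,\E|h|.
\end{equation}

\subsection{The dense case}

Here is our main result.

\begin{theo}\label{theo:main}
For every $M$ there are $C,\gamma>0$ such that, if $q\geq C$ and $E\subseteq X_1\times\dots\times X_t$ is a nondegenerate algebraic hypergraph of complexity at most $M$, then one of the following holds:
\begin{enumerate}[label=\normalfont(\roman*)]
\item\label{regular} there are partitions $\cP_i$ of $X_i(\F_q)$ into at most $C$ definable sets of complexity at most $C$ such that all $1$-bounded functions $h_i$ satisfy
\begin{equation}\label{eq:regular}
\bigl|\Lambda_E(h_1,\dots,h_t)-\Lambda_E(\E[h_1\mid\cP_1],\dots,\E[h_t\mid\cP_t])\bigr|\leq Cq^{-\gamma};
\end{equation}
\item\label{resonant} $E$ has an abelian relation of complexity at most $C$ with $\dim G\geq1$.
\end{enumerate}
\end{theo}

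For large $q$ the alternatives exclude each other, in a strong sense.

\begin{prop}\label{prop:converse}
For every $M$ there is $C$ with the following property. Suppose that $q\geq C$ and that $E$ and an abelian relation on it with $\dim G\geq1$ have complexity at most $M$. Then for any partitions $\cP_i$ into at most $q/C$ parts, definable or not, the left side of \eqref{eq:regular} is at least $1/C$ for some $1$-bounded $h_1,\dots,h_t$.
\end{prop}

When a group is present, its characters account for all correlations, up to a short list of twists.

\begin{theo}[Inverse theorem]\label{theo:inverse}
For every $M$ there are $C,\gamma>0$ as follows. Let $q$ and $E$ be as in Theorem~\ref{theo:main} and let $i\in[t]$. Then $E$ has an abelian relation of complexity at most $C$, possibly with $G=0$, such that for each $\delta\in[Cq^{-\gamma},1]$ there is a set $\cW$ of at most $C\delta^{-4}$ $1$-bounded functions on $X_i(\F_q)$ with this property: if $h_1,\dots,h_t$ are $1$-bounded and $|\Lambda_E(h_1,\dots,h_t)|\geq\delta$, then
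\[
\bigl|\E\,h_i\,\overline{w\psi}\bigr|\geq\delta^4/C\qquad\text{for some }w\in\cW\text{ and some phase }\psi.
\]
\end{theo}

We record two consequences of Theorem~\ref{theo:main}. In both, $C$ and $\gamma>0$ depend only on the complexity of $E$, and $q\geq C$. The first is a container theorem with boundedly many containers, all of them definable and independent. It is also a removal lemma with polynomial bounds.

\begin{corl}\label{corl:containers}
Let $E\subseteq X^t$ be nondegenerate, smooth, and nonresonant. There is a family $\mathcal J$ of at most $C$ definable $E$-independent sets of complexity at most $C$ such that every $I\subseteq X(\F_q)$ with $\Lambda_E(\one_I,\dots,\one_I)\leq\epsilon$ satisfies
\[
|I\setminus J|\leq C(\epsilon+q^{-\gamma})^{1/t}\,|X(\F_q)|\qquad\text{for some }J\in\mathcal J.
\]
If, in addition, $E$ contains a dense open subset of the diagonal, then every set of density at least $Cq^{-\gamma/t}$ contains an edge with pairwise distinct vertices.
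\end{corl}

The second is the analog of Theorem~\ref{theo:Tao} for any number of variables, of any dimension.

\begin{corl}\label{corl:expansion}
Let $P\colon X_1\times\dots\times X_{t-1}\to X_t$ be a morphism whose graph $E$ is nondegenerate and nonresonant. If the product of the densities of the sets $A_i\subseteq X_i(\F_q)$ is at least $Cq^{-\gamma}$, then $|P(A_1,\dots,A_{t-1})|\geq|X_t(\F_q)|/C$.
\end{corl}

\subsection{The sparse case}

Let $E\subseteq(\A^n)^t$ have codimension $c$ and let $f\colon\F_q^k\to\F_q^n$. From now on, $E[f]$ is the set of tuples $(y_1,\dots,y_t)$ of \emph{distinct} points with $(f(y_1),\dots,f(y_t))\in E$, and
\[
\Lambda_{E[f]}(h_1,\dots,h_t)=q^{c-kt}\sum_{y\in E[f]}h_1(y_1)\cdots h_t(y_t).
\]

\begin{theo}[Transference]\label{theo:transfer}
For every $M$ there is $d_0$ such that the following holds for all $\epsilon>0$ and all $q\geq q_0(M,\epsilon)$. Let $E\subseteq(\A^n)^t$ be a nondegenerate algebraic hypergraph of codimension $c$ and complexity at most $M$. Suppose that $2c/t<k\leq n$ and $d\geq d_0$.

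Then, for all but an $\epsilon$-fraction of the polynomial maps $f\colon\F_q^k\to\F_q^n$ of degree at most $d$, one can assign to each $h\colon\F_q^k\to[0,1]$ a function $\tilde h\colon\F_q^n\to[0,1]$ so that $|\E h-\E\tilde h|\leq\epsilon$ and
\[
\bigl|\Lambda_{E[f]}(h_1,\dots,h_t)-\Lambda_E(\tilde h_1,\dots,\tilde h_t)\bigr|\leq\epsilon\qquad\text{for all }h_1,\dots,h_t.
\]
\end{theo}

So every supersaturation result for $E$ passes to $E[f]$. Let $\alpha$ denote the largest density of an independent set.

\begin{corl}\label{corl:alpha}
If, in addition, $E$ is smooth and nonresonant, then $|\alpha(E[f])-\alpha(E)|\leq\epsilon$ for all but an $\epsilon$-fraction of the maps $f$, once $q$ is large in terms of $M$ and $\epsilon$.
\end{corl}

We add three comments on these statements.

\subsubsection*{The bound on $k$}
For nondegenerate $E$, the best value of $r$ in Theorem~\ref{theo:BDT} is $\lceil c/(t-1)\rceil$. When $r\geq1$, the condition $k>2c/t$ follows from $k\geq2r$. For $r=1$, and in particular for hypersurfaces, this is the bound $k\geq r+1$ of Theorem~\ref{theo:BDT}. If $k<c/(t-1)$, then $E[f]$ typically has far fewer edges than vertices, so $\alpha(E[f])=1-o(1)$.

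\subsubsection*{The bound on $d$}
The degree depends on neither $q$ nor $\epsilon$, so $f$ is specified by $O(\log q)$ random bits. This is too few for the union bound over containers that works for truly random sets.

\subsubsection*{The exponent $\gamma$}
Our proof uses compactness and gives no explicit value of $\gamma$. In this respect Theorem~\ref{theo:Tao} is more precise in the case it covers.

\section{Preliminaries}

\subsection{Counting points}

The implied constants in this subsection depend only on the complexity of the data.

\begin{theo}[Lang--Weil \cite{LW}]\label{theo:LW}
A constructible set $Z$ over $\F_q$ of dimension at most $e$ has $(\sigma+O(q^{-1/2}))q^e$ rational points. Here $\sigma$ is the number of $e$-dimensional geometric components of $\overline Z$ that are defined over $\F_q$.
\end{theo}

\begin{theo}[Chatzidakis--van den Dries--Macintyre \cite{CDM}]\label{theo:CDM}
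Let $q$ be large.
\begin{enumerate}[label=\normalfont(\alph*)]
\item\label{CDMa} In a constructible family of sets of dimension at most $e$, the parameters for which the integer $\sigma$ above takes a given value form a definable set of bounded complexity.
\item\label{CDMb} If $X$ is a variety and $V\subseteq X(\F_q)$ is definable, then there are a dense open $X^\circ\subseteq X$ and a finite \'etale morphism $\tilde V\to X^\circ$, of bounded complexity, such that $V\cap X^\circ$ is the image of $\tilde V(\F_q)$. Here $\tilde V$ may be reducible or empty. In particular, $V$ has density $\Omega(1)$ or $O(1/q)$.
\end{enumerate}
\end{theo}

For \ref{CDMb}, it is shown in \cite[\S2]{CDM} that $V$ is the image of the rational points of an algebraic set under a map with finite fibers. One discards the components that do not dominate $X$, factors out the purely inseparable part of the map (which is bijective on rational points), and shrinks $X$.

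The next result is due to Tao \cite[Lemma 5]{Tao} in large characteristic. For all characteristics see Pillay and Starchenko \cite[Corollary 1.3]{PS}; other proofs were given by Hrushovski and by Tao.

\begin{theo}[Algebraic regularity]\label{theo:ARL}
Let $\Omega\subseteq V\times V'$, where all three sets are definable. There are partitions $(V_a)$ of $V$ and $(V'_b)$ of $V'$ into $O(1)$ definable sets of bounded complexity, and numbers $d_{ab}\in[0,1]$, such that all $1$-bounded $h$, $h'$ satisfy
\[
\E_{V\times V'}\,\one_\Omega\,h\,h'=\sum_{a,b}d_{ab}\,\E[h\one_{V_a}]\,\E[h'\one_{V'_b}]+O(q^{-1/4}).
\]
\end{theo}

\subsection{Passing to a limit}\label{subsec:limit}

If Theorem~\ref{theo:main} or~\ref{theo:inverse} fails for some $M$, then for each $j$ there is a counterexample over a field $\F_{q_j}$, $q_j\geq j$, with $C=j$ and $\gamma=1/j$. Let $F$ be a nonprincipal ultraproduct of these fields and let $K$ be its algebraic closure. The field $F$ is perfect. Since irreducibility and dimension are definable in families \cite{DS}, the counterexamples define a nondegenerate variety $E$ over $F$. Conversely, any finite collection of varieties and morphisms over $F$ (or $K$) comes from objects of bounded complexity over $\F_{q_j}$ (or $\overline\F_{q_j}$), for almost all $j$.

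It is therefore enough to prove the two theorems for almost all $j$, with constants that may depend on objects over $K$. In Section~\ref{sec:zigzag} and \S\S\ref{subsec:modular}--\ref{subsec:finish} we work in this setting and write $q$ for $q_j$. The notation $\xi\approx\xi'$ means $|\xi-\xi'|\leq Cq^{-\gamma}$ for some $C,\gamma>0$ that are independent of $j$ and of all $1$-bounded functions involved.

\subsection{Generic points and groups}

For tuples $a$, $b$ in a large algebraically closed extension of $K$, let $\acl(a)$ be the algebraic closure of $K(a)$. Let $\dim(a/b)$ be the transcendence degree of $K(a,b)$ over $K(b)$. Independence means algebraic independence, over $K$ unless another base is named. We write $x_S=(x_i)_{i\in S}$ and $x_{-i}=(x_j)_{j\neq i}$.

\begin{lemma}\label{lemma:spread}
Let $x$ be a generic point of a variety $Q\subseteq X_1\times\dots\times X_m$ that dominates each factor. Let $G$ be a connected commutative algebraic group, and let $g_i\in G(\acl(x_i))$ be generic points of $G$ with $\sum_ig_i=0$. Then the loci $\Phi_i$ of $(x_i,g_i)$, restricted to suitable open sets $X_i^\circ$, form an abelian relation on $Q$.
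\end{lemma}
\begin{proof}
Condition \ref{R1} holds over dense open sets. The points of $\prod_iX_i^\circ$ that satisfy \ref{R2} form the image of a closed set under a finite morphism. This image is closed and contains $x$.
\end{proof}

We use the following form of the abelian group configuration theorem.

\begin{theo}[{Chernikov--Peterzil--Starchenko \cite[Theorem F]{CPS}}]\label{theo:CPS}
Let $m\geq4$ and let $a_1,\dots,a_m$ be tuples such that any $m-1$ of them are independent and each is algebraic over the others. Suppose that $a_S$ and $a_T$ are independent over $\acl(a_S)\cap\acl(a_T)$ whenever $[m]=S\sqcup T$ and $|S|=2$. Then, after extending $K$ by parameters independent of the $a_i$, there are a connected commutative algebraic group $G$ and generic points $g_i$ of $G$ such that $\sum_ig_i=0$ and $\acl(g_i)=\acl(a_i)$ for all $i$.
\end{theo}

The theorem is proved in \cite{CPS} for all stable theories, with a type-definable group. In an algebraically closed field such a group is definably isomorphic to an algebraic group \cite[Chapter 7]{Mar}.

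\section{Zigzags in algebraic bipartite graphs}\label{sec:zigzag}

\subsection{Overview}

Split the coordinates of an edge into two sets $S$ and $T$. The hypergraph then becomes a bipartite graph joining $x_S$ to $x_T$. The simplest such graphs are given by an equation $u(x_S)=u'(x_T)$; they are disjoint unions of complete bipartite graphs. We show that, for the purpose of counting edges between sets, every algebraic bipartite graph can be replaced by a dense weighted subgraph of a graph of this kind.

As an illustration, consider the equation $x_1x_2=x_3x_4$ in a group. The splittings $12|34$ and $13|24$ already have the simple form. The splitting $14|23$ has it when the group is commutative. Otherwise the replacement enlarges the hypergraph, and this is how noncommutative groups drop out of Theorem~\ref{theo:main}.

To keep track of weights we parameterize the edges. A \emphd{system} is a variety $W$ over $F$ with dominant morphisms $x_i\colon W\to X_i$, $i\in[m]$. We also write $x_i$ for the image of a generic point. The \emphd{locus} $Q(W)$ is the closure of the image of $W$ in $\prod_iX_i$, and
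\[
\Lambda_W(h_1,\dots,h_m)=\E_{w\in W(\F_q)}\prod_ih_i(x_i(w)).
\]
Replacing $W$ by a dense open subset preserves $Q(W)$ and changes $\Lambda_W$ by $O(1/q)$.

\begin{theo}\label{theo:zigzag}
Let $W$ be a system, let $[m]=S\sqcup T$ with $S,T\neq\varnothing$, and let $\ell_0$ be the transcendence degree of $\acl(x_S)\cap\acl(x_T)$ over $K$. There is a system $W'$, with the same varieties $X_i$, such that
\[
\Lambda_{W'}\approx\Lambda_W,\qquad Q(W')\supseteq Q(W),\qquad\dim Q(W')=\dim x_S+\dim x_T-\ell_0.
\]
\end{theo}

It matters that $\Lambda_{W'}$ and $\Lambda_W$ are evaluated at the \emph{same} functions. The Cauchy--Schwarz inequality would lose the functions indexed by $T$.

\subsection{Long zigzags}\label{subsec:long}

Choose tuples $a\supseteq x_S$ and $b\supseteq x_T$ that generate the relative algebraic closures of $F(x_S)$ and $F(x_T)$ in the function field $F(W)$. The field $\acl(a)\cap\acl(b)$ is stable under automorphisms over $F(W)$. So the minimal polynomials of its elements over $F(W)$ have coefficients in $F(a)\cap F(b)$. Hence there is a tuple $u$ in $F(a)\cap F(b)$ with
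\[
\acl(u)=\acl(a)\cap\acl(b),\qquad\dim u=\ell_0.
\]
We include $u$ in both $a$ and $b$.

Let $A$ and $B$ be the loci of $a$ and $b$. The generic fibers of $W\to A$ and $W\to B$ are geometrically irreducible, by the choice of $a$ and $b$. After shrinking $W$, $A$, and $B$, we may assume that both maps are flat and surjective, with geometrically irreducible fibers of dimensions $d_A$ and $d_B$. We may also assume that all fibers of $u$ on $A$ have dimension at most $\rho=\dim A-\ell_0$.

A \emphd{zigzag} of length $\ell$ is a sequence $(w_1,\dots,w_\ell)$ of points of $W$ with
\[
b(w_1)=b(w_2),\qquad a(w_2)=a(w_3),\qquad b(w_3)=b(w_4),\qquad\dots
\]
Its vertices are $p_0=a(w_1)$, $p_1=b(w_1)$, $p_2=a(w_2)$, \dots, $p_\ell$, so that $w_j$ joins $p_{j-1}$ to $p_j$. The value of $u$ is constant along a zigzag. Let $Z_\ell$ be the set of zigzags of length $\ell$. The map $Z_{\ell+1}\to Z_\ell$ is open and surjective with geometrically irreducible fibers, so each $Z_\ell$ is a variety. It contains the constant zigzags $(w,\dots,w)$. Hence every $w_j$ in a generic zigzag is generic in $W$.

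\begin{lemma}\label{lemma:long}
For all large $j$, the vertices $p_0$ and $p_j$ of a generic zigzag are independent over $u$.
\end{lemma}
\begin{proof}
By construction, $p_0$ and $p_{j+1}$ are independent over $p_j$. Therefore
\[
\dim(p_0/p_j)=\dim(p_0/p_j,p_{j+1})\leq\dim(p_0/p_{j+1}).
\]
For large $j$ equality holds. The locus of $p_0$ over $\acl(p_j,p_{j+1})$ is then defined over both $\acl(p_j)$ and $\acl(p_{j+1})$. Its smallest field of definition lies in their intersection, which is $\acl(u)$. Thus $\dim(p_0/u)\leq\dim(p_0/p_j)$.
\end{proof}

\subsection{Singular values}

Give $W(\F_q)$ the uniform measure, and give $A(\F_q)$ and $B(\F_q)$ its images. Let $R\colon L^2(B)\to L^2(A)$ be the conditional expectation operator, and let $\Pi=RR^*$, so that $0\leq\Pi\leq1$. By Theorem~\ref{theo:LW}, the fibers of $W$ over rational points of $A$ and $B$ have $(1+O(q^{-1/2}))q^{d_A}$ and $(1+O(q^{-1/2}))q^{d_B}$ rational points. So the random walk of length $\ell$ is uniform on $Z_\ell(\F_q)$ up to a factor $1+O(q^{-1/2})$. For $1$-bounded $h$, $h'$ and fixed $j$, this gives
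\begin{equation}\label{eq:walk}
\E_{Z_{2j}}\overline{h(p_0)}h(p_{2j})\approx\langle\Pi^jh,h\rangle,\qquad
\E_{Z_{2j+1}}\overline{h(p_0)}h'(p_{2j+1})\approx\langle\Pi^jRh',h\rangle.
\end{equation}
The next lemma says that $R$ behaves like a partial isometry.

\begin{lemma}\label{lemma:isometry}
For each fixed $j$ and all $1$-bounded $h$, $h'$, we have $\langle\Pi^jRh',h\rangle\approx\langle Rh',h\rangle$.
\end{lemma}
\begin{proof}
Fix $L$ such that Lemma~\ref{lemma:long} applies to $p_{2L}$. The endpoint map $Z_{2L}\to A\times A$ then has image of dimension $\dim A+\rho$. So its generic fiber dimension $e$ satisfies
\[
\rho+e=L(d_A+d_B).
\]
Let $Z^\circ\subseteq Z_{2L}$ be the union of the fibers of dimension at most $e$. It is dense, constructible, and invariant under reversal. Define a matrix indexed by $A(\F_q)$ by
\[
H(p,p')=q^{-\rho-e}\,\bigl|\{z\in Z^\circ(\F_q):z\text{ has endpoints }p,p'\}\bigr|.
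\]
This matrix is symmetric and nonnegative. Its entries are $O(q^{-\rho})$ and its row sums are at most $1+O(q^{-1/2})$. It is block diagonal, with one block $H_v$ of size $O(q^\rho)$ for each value $v$ of $u$.

\begin{claim}
The operator norm of $H^2-H^4$ is $\approx0$.
\end{claim}

To see this, fix a block. Its eigenvalues $\lambda$ satisfy $|\lambda|\leq1+O(q^{-1/2})$, and $\tr H_v^2=O(1)$. The number $q^{2i(\rho+e)}\tr H_v^{2i}$ counts closed chains of $2i$ elements of $Z^\circ(\F_q)$ on which $u=v$. These chains form a constructible set of bounded complexity and of dimension at most $2i(\rho+e)$. By Theorem~\ref{theo:LW},
\[
\tr H_v^{2i}=\sigma_i+O_i(q^{-1/2})
\]
with a nonnegative integer $\sigma_i$. For large $q$ and $i$ in any bounded range, the $\sigma_i$ are nonincreasing, and $\sigma_1=O(1)$. So $\sigma_i=\sigma_{i+1}$ for some $i=O(1)$, which means that
\[
\sum_\lambda\lambda^{2i}(1-\lambda^2)=O(q^{-1/2}).
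\]
The negative terms add up to $O(q^{-1/2})$, so every term is $O(q^{-1/2})$. Hence $|\lambda^2(1-\lambda^2)|^i=O(q^{-1/2})$ for all $\lambda$, uniformly in $v$. This proves the claim.

Chains of $i$ elements of $Z^\circ$ form a dense constructible subset of $Z_{2Li}$. By \eqref{eq:walk}, it follows that $\E\,\overline h\cdot H^ih\approx\langle\Pi^{Li}h,h\rangle$. Let $\mu$ be the spectral measure of $h$ for $\Pi$. It is supported on $[0,1]$ and has mass at most $1$. The claim gives
\[
\int(\lambda(1-\lambda))^{2L}\,d\mu\leq\int(\lambda^{2L}-\lambda^{4L})\,d\mu\approx0.
\]
By H\"older's inequality, $\int\lambda(1-\lambda)\,d\mu\approx0$. Finally,
\[
\|R^*(1-\Pi^j)h\|^2=\int\lambda(1-\lambda^j)^2\,d\mu\leq j\int\lambda(1-\lambda)\,d\mu\approx0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:zigzag}]
Take $W'=Z_\ell$ for a large odd $\ell$, reading $x_S$ from $p_0$ and $x_T$ from $p_\ell$. The constant zigzags show that $Q(W')\supseteq Q(W)$. The dimension formula is Lemma~\ref{lemma:long}. For the estimate, apply \eqref{eq:walk} and Lemma~\ref{lemma:isometry} with $\overline h=\prod_{i\in S}h_i(x_i)$ and $h'=\prod_{i\in T}h_i(x_i)$.
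\end{proof}

\section{Proofs of Theorems~\ref{theo:main} and~\ref{theo:inverse}}

\subsection{Modular systems}\label{subsec:modular}

A system is \emphd{nondegenerate} if any $m-1$ of the $x_i$ are independent. Such a system is \emphd{modular} if $\acl(x_S)\cap\acl(x_T)$ has transcendence degree $\codim Q(W)$ for every partition $[m]=S\sqcup T$ into nonempty parts.

\begin{lemma}\label{lemma:modular}
For every nondegenerate system $W_0$ there is a modular system $W$ with $\Lambda_W\approx\Lambda_{W_0}$ and $Q(W)\supseteq Q(W_0)$.
\end{lemma}
\begin{proof}
Among the systems with the last two properties, choose $W$ with $\codim Q(W)$ minimal. It is nondegenerate because $Q(W)\supseteq Q(W_0)$. For any partition, Theorem~\ref{theo:zigzag} gives another such system, whose locus has codimension $\ell_0\leq\codim Q(W)$. By minimality, equality holds.
\end{proof}

\begin{lemma}\label{lemma:group}
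If $W$ is modular and $m\geq4$, then $Q(W)$ has an abelian relation over $K$ with $\dim G=\codim Q(W)$.
\end{lemma}
\begin{proof}
Put $c=\codim Q(W)$ and $n_i=\dim X_i$. Choose $a_i$ with $\acl(a_i)=\acl(x_i)\cap\acl(x_{-i})$. Then $\dim a_i=c$, and
\[
\dim(x_i/a_i)=\dim(x_i/x_{-i})=n_i-c.
\]
The whole tuple $a=(a_1,\dots,a_m)$ is algebraic over $x_{-i}$. So $x_i$ has dimension $n_i-c$ over any set that contains $a_i$ and lies in $\acl(x_{-i})$. Adding the $x_i$ one at a time, we obtain, for every partition $[m]=S\sqcup T$,
\[
\dim(x/a)=\sum_i(n_i-c),\qquad\dim(x_S/a_S)=\dim(x_S/a_S,x_T)=\sum_{i\in S}(n_i-c).
\]
The first formula gives $\dim a=(m-1)c$. Any $m-1$ of the $a_i$ are independent, so each $a_i$ is algebraic over the others.

The second formula says that $x_S$ and $x_T$ are independent over $a_S$. Hence $\acl(x_S)\cap\acl(x_T)\subseteq\acl(a_S)$, and the same holds with $a_T$. Thus $\acl(a_S)\cap\acl(a_T)=\acl(x_S)\cap\acl(x_T)$. This field has transcendence degree $c=\dim a_S+\dim a_T-\dim a$, so $a_S$ and $a_T$ are independent over it.

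Apply Theorem~\ref{theo:CPS}, choosing the new parameters independent of $x$. By Lemma~\ref{lemma:spread}, $Q(W)$ has an abelian relation with $\dim G=c$ over an extension of $K$. The relation is defined over a finitely generated $K$-algebra. As $K$ is algebraically closed, we can specialize it at a general $K$-point.
\end{proof}

\subsection{Doubling}

We now return to the hypergraph $E$. Put $m=2(t-1)\geq4$.

\begin{prop}\label{prop:reduce}
There are a system $W$ with factors $X_1,\dots,X_{t-1},X_1,\dots,X_{t-1}$ and an abelian relation $(G;\Phi_1,\dots,\Phi_m)$ on $Q(W)$ with $\dim G=\codim Q(W)$ such that, for some $\gamma>0$ and all $1$-bounded $h_i$,
\begin{equation}\label{eq:double}
|\Lambda_E(h_1,\dots,h_t)|^2\leq|\Lambda_W(h_1,\dots,h_{t-1},\overline h_1,\dots,\overline h_{t-1})|+O(q^{-\gamma}).
\end{equation}
Moreover, $\Phi_1,\dots,\Phi_{t-1}$ are part of an abelian relation on $E$ with the same group.
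\end{prop}
\begin{proof}
Let $B$ be a model of the relative algebraic closure of $F(x_t)$ in $F(E)$. Shrink $E$ and $B$ as in \S\ref{subsec:long}, and put $W_0=E\times_BE$. Its generic point consists of two generic edges $(x_1,\dots,x_{t-1},x_t)$ and $(x'_1,\dots,x'_{t-1},x_t)$ that are independent over $x_t$. Take the $x_i$ and $x_i'$ with $i<t$ as the coordinates of $W_0$. The Cauchy--Schwarz inequality over $B$ gives \eqref{eq:double} for $W_0$.

Any $t-2$ of the $x_i'$ are independent of each other and of $x_t$, and hence of the whole first edge. By this and the symmetric statement, $W_0$ is nondegenerate. Lemmas~\ref{lemma:modular} and~\ref{lemma:group} now provide $W$ and the relation.

The generic point of $W_0$ maps into $Q(W)\cap\prod_iX_i^\circ$. So there are generic points $g_i\in\Phi_i(x_i)$ and $g'_i\in\Phi_{t-1+i}(x'_i)$ of $G$ with
\[
\sum_{i<t}g'_i=-\sum_{i<t}g_i=:g_t.
\]
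The point $g_t$ is algebraic over each of the two edges. They are independent over $x_t$, so $g_t\in G(\acl(x_t))$. It is generic, being a sum of independent generic points. Lemma~\ref{lemma:spread} completes the proof.
\end{proof}

By permuting the coordinates, we can make any given factor of $E$ play the role of $X_1$.

\subsection{Finishing the proofs}\label{subsec:finish}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Suppose that $E$ is not resonant over $K$, since otherwise \ref{resonant} holds for almost all $j$. Then $G=0$ in Proposition~\ref{prop:reduce}, so $W$ dominates the product of its factors. Shrink $W$ so that all nonempty fibers of this map have the generic dimension. By Theorems~\ref{theo:LW} and~\ref{theo:CDM}\ref{CDMa},
\[
\Lambda_W(h_1,\dots,h_m)\approx\sum_{\sigma=1}^{O(1)}\sigma\,\E\Bigl[\one_{\Omega_\sigma}\prod_ih_i\Bigr]
\]
for some definable sets $\Omega_\sigma$ of bounded complexity. Apply Theorem~\ref{theo:ARL} to each $\Omega_\sigma$, separating the first factor from the rest. Let $\cP_1$ be the common refinement of the resulting partitions of $X_1(\F_q)$.

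If $\E[h_1\mid\cP_1]=0$, then $\Lambda_W\approx0$, and so $\Lambda_E\approx0$ by \eqref{eq:double}. Applying this to $\frac12(h_1-\E[h_1\mid\cP_1])$ shows that we may replace $h_1$ by $\E[h_1\mid\cP_1]$ in $\Lambda_E$. Doing the same for each coordinate gives \ref{regular}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:inverse}]
We may assume $i=1$. Take $W$ and $G$ from Proposition~\ref{prop:reduce}, and put $g=\dim G$. Shrink $W$ so that it maps into $\prod_lX_l^\circ$ and its fibers over $Q(W)$ have at most the generic dimension. Since $\codim Q(W)=g$, the image of the uniform measure on $W(\F_q)$ has density at most
\begin{equation}\label{eq:majorant}
O(q^g)\sum_{\phi_1,\dots,\phi_m}\one[\phi_1(x_1)+\dots+\phi_m(x_m)=0]
\end{equation}
with respect to the uniform measure on $\prod_lX_l(\F_q)$. The sum is over the $O(1)$ choices of branches.

Put $\eta=\delta^2/2$. Call a $1$-bounded function $h$ \emph{active} if $|\Lambda_W(h,h_2,\dots,h_m)|\geq\eta$ for some $1$-bounded $h_2,\dots,h_m$. By \eqref{eq:double}, the function $h_1$ in the theorem is active. Write $\|h\|_*$ for the maximum of $|\E h\overline\psi|$ over the phases $\psi$ on $X_1$.

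Let $h_1^{(1)},\dots,h_1^{(s)}$ be active. Choose witnesses $h_l^{(j)}$, $2\leq l\leq m$, for which the values of $\Lambda_W$ are real and at least $\eta$. By the Cauchy--Schwarz inequality, \eqref{eq:majorant}, and orthogonality of characters,
\[
\eta^2s^2\leq\E_W\Bigl|\sum_j\prod_lh_l^{(j)}\Bigr|^2
\leq O(q^g)\sum_{\phi_1,\dots,\phi_m}\sum_{j,j'}\E_\chi\prod_l\Bigl|\E\,h_l^{(j)}\overline{h_l^{(j')}}\,(\chi\circ\phi_l)\Bigr|.
\]
Bound the factor with $l=1$ by its maximum, use the Cauchy--Schwarz inequality and \eqref{eq:parseval} for $l=2,3$, and bound the other factors by $1$. This yields, for a constant $C_1$,
\begin{equation}\label{eq:list}
\eta^2s^2\leq C_1\sum_{j,j'}\bigl\|h_1^{(j)}\overline{h_1^{(j')}}\bigr\|_*.
\end{equation}

Consider families of active functions in which $\|w\overline{w'}\|_*<\eta^2/(2C_1)$ for all distinct members $w$, $w'$. By \eqref{eq:list}, such a family has at most $2C_1\eta^{-2}$ members. Let $\cW$ be a maximal one. Every active $h$ satisfies $\|h\overline w\|_*\geq\eta^2/(2C_1)$ for some $w\in\cW$. This follows from maximality if $h\notin\cW$, and from \eqref{eq:list} with $s=1$ if $h\in\cW$.
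\end{proof}

\subsection{The converse and the corollaries}

Outside a set of edges of density $O(1/q)$, each marginal of the uniform measure on $E(\F_q)$ has bounded density. Hence, for $1$-bounded functions,
\begin{equation}\label{eq:marginal}
|\Lambda_E(h_1,\dots,h_t)|=O(\E|h_i|+1/q)\qquad\text{for each }i.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:converse}]
Choose branches $\phi_i$ whose values add up to zero on an $\Omega(1)$ fraction of the edges. Let $h_i=\chi\circ\phi_i$ for a uniformly random character $\chi$. Then $\E_\chi\Lambda_E(h_1,\dots,h_t)=\Omega(1)$. On the other hand, \eqref{eq:parseval}, applied to the indicator of each cell, gives
\[
\E_\chi\,\E\bigl|\E[h_1\mid\cP_1]\bigr|^2=O(|\cP_1|/q).
\]
By \eqref{eq:marginal}, the second term in \eqref{eq:regular} has mean modulus $O(C^{-1/2})$. The result follows for large $C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corl:containers}]
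Let $\cP$ be the common refinement of the partitions from Theorem~\ref{theo:main}. Then \eqref{eq:regular} holds for $\cP$ with twice the error. Choose one open set $X^\circ$ that works in Theorem~\ref{theo:CDM}\ref{CDMb} for all cells.

Suppose that $\prod_i(V_i\cap X^\circ)$ contains an edge, where $V_i\in\cP$. The pullback of $E$ to $\prod_i\tilde V_i$ is \'etale over $E$, so it is smooth of pure dimension $\dim E$. It has a rational point. The unique geometric component through this point is defined over $\F_q$. By Theorem~\ref{theo:LW}, it follows that $\Lambda_E(\one_{V_1},\dots,\one_{V_t})=\Omega(1)$.

Let $\mathcal J$ consist of all independent unions of sets $V\cap X^\circ$. Given $I$, let $J$ be the union of the sets $V\cap X^\circ$ over the cells in which $I$ has relative density greater than $\theta=C_1(\epsilon+q^{-\gamma})^{1/t}$. If $J$ contained an edge, then \eqref{eq:regular} would give $\epsilon\geq\Omega(\theta^t)-O(q^{-\gamma})$, which is false for large $C_1$. So $J\in\mathcal J$, and $I\setminus J$ has density at most $\theta+O(1/q)$.

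If $E$ contains a dense open subset of the diagonal, then every independent set has density $O(1/q)$. The edges with a repeated vertex form an $O(1/q)$ fraction of all edges. So the last assertion follows by taking $\epsilon=O(1/q)$ and enlarging $C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corl:expansion}]
We may assume $\gamma\leq1/2$. Let $\beta$ be the product of the densities of the $A_i$. For $i<t$, choose a cell $V_i$ that contains $\Omega(|A_i|)$ points of $A_i$. Then choose a cell $V_t$ that receives an $\Omega(1)$ fraction of $V_1\times\dots\times V_{t-1}$ under $P$. By \eqref{eq:marginal}, $V_t$ has density $\Omega(\beta)$, and hence density $\Omega(1)$ by Theorem~\ref{theo:CDM}\ref{CDMb}. If $P(A_1,\dots,A_{t-1})$ missed half of $V_t$, then \eqref{eq:regular} would give $0\geq\Omega(\beta)-O(q^{-\gamma})$. This is false when $C$ is large.
\end{proof}

\section{Proof of Theorem~\ref{theo:transfer}}

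\subsection{Setup}

Put $X=\F_q^n$ and $Y=\F_q^k$, and let $f$ be a uniformly random polynomial map of degree at most $d$. By interpolation, its values at any $d+1$ distinct points are independent and uniform (see \cite[Lemma 5.1]{BDT}). This is all we use about $f$.

Let $E^\circ$ be the dense subset of $E$ on which each projection to $t-1$ factors has fibers of dimension $n-c$. Define
\[
\kappa=q^c\one_{E^\circ},\qquad\Lambda(h_1,\dots,h_t)=\E_{X^t}\,\kappa\prod_ih_i.
\]
There is a constant $\beta=\beta(M)\geq1$ such that \emph{the average of $\kappa$ in any one variable is at most $\beta$}, for all values of the other variables. For $1$-bounded functions, $\Lambda=\Lambda_E+O(q^{-1/2})$.

Split $Y$ into $s\geq t$ parts $Y_1,\dots,Y_s$ of nearly equal size, where $s$ will depend only on $M$ and $\epsilon$. Put
\[
\nu_j(x)=q^n\,|Y_j\cap f^{-1}(x)|/|Y_j|,\qquad\mu_j=(1+\nu_j)/2.
\]
Both functions have mean $1$. Below, $o(1)$ refers to $q\to\infty$ with all other parameters fixed, and is uniform in the functions involved.

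Assign distinct parts to the $t$ positions. To simplify notation, we call the part in position $i$ simply $Y_i$. There are boundedly many assignments, so our estimates will hold for all of them at once. A real function $h_j$ on $X$ is \emphd{admissible} in position $j$ if $|h_j|\leq\mu_j$. A \emphd{dual function} in position $i$ has the form
\[
D(x_i)=\E_{x_{-i}}\,\kappa(x_1,\dots,x_t)\prod_{j\neq i}h_j(x_j).
\]
We call $D$ \emphd{admissible} if all the $h_j$ are admissible, and \emphd{dense} if all of them are real and $1$-bounded. A dense dual function satisfies $|D|\leq\beta$ and is $2^{t-1}$ times an admissible one. Let $D_i^*$ and $D_i^1$ be the dual functions obtained from $h_j=\mu_j$ and $h_j=1$, respectively.

\subsection{Spectral estimates}

We need the matrix Bernstein inequality \cite[Theorem 1.6]{Tro}. Let $\Xi_y$ be independent, mean zero, $N_1\times N_2$ random matrices of norm at most $R$, and suppose that $\sum_y\E\,\Xi_y\Xi_y^*$ and $\sum_y\E\,\Xi_y^*\Xi_y$ have norm at most $v$. Then
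\begin{equation}\label{eq:bernstein}
\mathbb P\Bigl[\bigl\|\textstyle\sum_y\Xi_y\bigr\|\geq z\Bigr]\leq(N_1+N_2)\exp\Bigl(-\frac{z^2/2}{v+Rz/3}\Bigr).
\end{equation}

\begin{lemma}\label{lemma:spectral}
For each $C_0$ there is $d_0=d_0(M,C_0)$ with the following property. Let $d\geq d_0$, and let $\cT$ be a family of $O(q^{C_0})$ $1$-bounded functions on $X$ that does not depend on $f$. With probability $1-o(1)$, for each position $i$:
\begin{enumerate}[label=\normalfont(\alph*)]
\item\label{Sa} $\E(\nu_i-1)D^2=o(1)$ for all admissible dual functions $D$ in position $i$;
\item\label{Sb} $\E(\nu_i-1)\tau=o(1)$ and $\E(\nu_i-1)\tau D=o(1)$ for all $\tau\in\cT$ and all dense dual functions $D$ in position $i$;
\item\label{Sc} $\E(D_i^*-D_i^1)^2=o(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $[t]\setminus\{i\}=S\sqcup T$ with $|S|=\lceil(t-1)/2\rceil$ and $|T|=\lfloor(t-1)/2\rfloor\geq1$. Give the $j$th copy of $X$ the probability measure with density $\mu_j$. For $x\in X$, let $A_x\colon L^2(X^T)\to L^2(X^S)$ be the operator with kernel $\kappa(x,\cdot,\cdot)$, and put
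\[
Z_x=A_x\otimes A_x^*,\qquad B=\E_x(\nu_i(x)-1)Z_x=\E_{y\in Y_i}Z_{f(y)}-\E_xZ_x.
\]
An admissible dual function has the form $D(x)=\langle A_xg_T,g_S\rangle$ with real $1$-bounded $g_S$, $g_T$. Then $D(x)^2=\langle Z_x(g_T\otimes g_S),g_S\otimes g_T\rangle$, and so
\[
|\E(\nu_i-1)D^2|\leq\|B\|.
\]

We first bound $\|B\|$ for a \emph{uniformly random function} $f\colon Y\to X$. Call an event \emph{overwhelming} if it fails with probability $O(q^{-N})$ for every $N$.

\begin{claim}
Let $\theta\colon X^l\to[0,O(q^c)]$ have average $O(1)$ in any one variable, for all values of the others. Then, with overwhelming probability, its average against $\mu_{j_1}\otimes\dots\otimes\mu_{j_l}$, for distinct $j_1,\dots,j_l$, is at most $q^{(c-kl)_++o(1)}$.
\end{claim}

Indeed, average the first variable against $\mu_{j_1}$. By the Chernoff bound and a union bound over the other variables, the result is overwhelmingly at most $O(1+q^{c-k}\log^2q)$ everywhere. Its uniform average in any remaining variable is still $O(1)$. The parts are independent, so we can repeat this for each variable. This proves the claim.

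Apply the claim to $\kappa$, with some variables fixed in all possible ways. Overwhelmingly, all row and column averages of all the $Z_x$ are at most
\[
\Delta=q^{(c-k|S|)_++(c-k|T|)_++o(1)}\leq q^{k-1+o(1)}.
\]
To check the last inequality, recall that $kt>2c$. If both positive parts are nonzero, their sum is $2c-k(t-1)<k$. If exactly one is nonzero, then $t$ is even and the sum is $c-kt/2+k<k$. In all cases the sum is an integer less than $k$.

The kernel of $\E_xZ_x$ is $\E_x\kappa(x,z_S,z_T)\kappa(x,z'_S,z'_T)$, with rows indexed by $(z_S,z_T')$. It is at most $\beta q^c$, and its uniform average in any one variable is at most $\beta^2$. A row or column average involves one variable for each $j\neq i$. Since $k(t-1)>c$, the claim shows that these averages are overwhelmingly at most $q^{o(1)}$.

On these events, the Schur test gives $\|Z_x\|\leq\Delta$. The symmetric nonnegative kernels $\E_xZ_xZ_x^*$ and $\E_xZ_x^*Z_x$ have row averages, and hence norms, at most $\Delta q^{o(1)}$. Now condition on $f$ outside $Y_i$, and apply \eqref{eq:bernstein} to $\Xi_y=(Z_{f(y)}-\E_xZ_x)/|Y_i|$. We may take $R,v\leq q^{-1+o(1)}$. Thus $\|B\|\leq q^{-1/3}$ with overwhelming probability. Since always $\|B\|\leq2q^{2c}$, we conclude that, for fixed $\ell$ and large $q$,
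\[
\E_f\tr(BB^*)^\ell\leq2q^{nt-2\ell/3}.
\]

This trace is a polynomial of degree at most $2\ell t$ in the indicators $\one[f(y)=x]$. So its expectation is the same for a random polynomial map of degree at most $d$, provided $d\geq2\ell t$. For such a map, Markov's inequality gives
\begin{equation}\label{eq:tail}
\mathbb P[\|B\|>q^{-1/4}]\leq2q^{nt-\ell/6}.
\end{equation}
Taking $\ell>6(nt+C_0+1)$ proves \ref{Sa}.

For \ref{Sb}, use the uniform measure on each copy of $X$. Then $\|A_x\|\leq\beta$ by the Schur test. The same application of \eqref{eq:bernstein} and the same moment comparison give \eqref{eq:tail} for the operator $\E_x(\nu_i(x)-1)\tau(x)A_x$ and for the scalar $\E(\nu_i-1)\tau$. Take a union bound over $\tau\in\cT$.

For \ref{Sc}, expand $\prod_j\mu_j$. This writes $D_i^*$ as an average of dual functions with $h_j=\nu_j$ for $j$ in some set $I$, and $h_j=1$ otherwise. Each has expectation $D_i^1$ over $f$. Its variance comes from pairs of tuples in $\prod_{j\in I}Y_j$ that agree on a nonempty set $I'$. Averaged over $X$, such pairs contribute $O(q^{-k|I'|})$ if $|I'|<t-1$, because the relevant marginal of $\kappa$ is bounded. They contribute $O(q^{c-k(t-1)})$ if $|I'|=t-1$. Both bounds are $o(1)$, so Markov's inequality gives \ref{Sc}.
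\end{proof}

\subsection{Densification and dense models}

The first of the next two lemmas is the densification argument of \cite{CFZ}.

\begin{lemma}\label{lemma:densify}
Suppose that \ref{Sa} and \ref{Sc} hold. If $h_1,\dots,h_t$ are admissible and $|\E h_iD|\leq\xi$ for all dense dual functions $D$ in position $i$, then $|\Lambda(h_1,\dots,h_t)|=O(\xi^{2^{1-t}})+o(1)$.
\end{lemma}
\begin{proof}
Take $j\neq i$. Let $D$ be the dual function in position $j$ formed from the other $h_l$, and let $D'$ be its truncation to $[-\beta,\beta]$. Since $|D|\leq D_j^*$ and $D_j^1\leq\beta$, we have $|D-D'|\leq|D_j^*-D_j^1|$. By the Cauchy--Schwarz inequality, \ref{Sa}, and \ref{Sc},
\[
\Lambda(h_1,\dots,h_t)^2=(\E h_jD)^2\leq\E\mu_jD^2=\E D^2+o(1)=\E DD'+o(1).
\]
Here $\E DD'$ is $2\beta$ times the value of $\Lambda$ with $h_j$ replaced by $D'/(2\beta)$. This function is both admissible and $1$-bounded. After doing this for every $j\neq i$, we arrive at $\E h_iD$ with $D$ dense.
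\end{proof}

The second lemma uses Theorem~\ref{theo:inverse} to keep $d_0$ independent of the accuracy.

\begin{lemma}\label{lemma:model}
There is $d_0=d_0(M)$ such that, for $d\geq d_0$ and any fixed $\xi>0$, the following holds with probability $1-o(1)$. For every $j\in[s]$ and every $h$ with $0\leq h\leq\nu_j$, there is $\tilde h\colon X\to[0,1]$ such that $|\E(h-\tilde h)D|\leq\xi$ whenever $D=1$ or $D$ is a dense dual function in any position.
\end{lemma}
\begin{proof}
Let $\eta>0$ be small in terms of $\xi$ and $M$. Apply Theorem~\ref{theo:inverse} with $\delta=\eta/2$ in every position. Let $\cT_1$ consist of the resulting functions $w\psi$ and their conjugates. Let $\cT$ consist of the products of at most $L$ members of $\cT_1$, including the empty product, where $L=L(M,\eta)$ is large enough for the polynomials below.

There are $O_\eta(1)$ twists and $O(1)$ branches, and a product of phases with the same branch is again a phase. Hence $|\cT|=O_\eta(q^{C_0})$, where $C_0$ depends \emph{only on $M$}. So we may assume that Lemma~\ref{lemma:spectral} holds for $\cT$. Write $\nu=\nu_j$.

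Let $D$ be a dense dual function. Let $\mathcal C$ be the convex hull of the functions $\pm R\operatorname{Re}\tau$ and $\pm R\operatorname{Im}\tau$ with $\tau\in\cT_1$, where $R=O(\eta^{-4})$ is sufficiently large. We claim that $\E|D-g_0|\leq\eta$ for some $g_0\in\mathcal C$. If not, the minimax theorem gives a real $1$-bounded function $h'$ with
\[
\beta\geq\E h'D>\eta+\max_{g_0\in\mathcal C}\E h'g_0.
\]
In particular $\E h'D>\eta$. Theorem~\ref{theo:inverse} then shows that the maximum is $\Omega(R\eta^4)$, a contradiction.

Choose a polynomial $p$ that approximates truncation to $[-\beta,\beta]$ within $\eta$ on $[-R,R]$, and put $g=p(g_0)$. Then $|g|\leq\beta+1$ and $\E(D-g)^2=O(\eta)$. The functions $g$ and $g^2$ are linear combinations of members of $\cT$ with coefficients of total modulus $O_\eta(1)$. Expanding $(D-g)^2$ and using \ref{Sa} and \ref{Sb}, we get $\E\nu(D-g)^2=O(\eta)+o(1)$. Thus
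\begin{equation}\label{eq:approx}
\E(1+\nu)|D-g|=O(\sqrt\eta)+o(1).
\end{equation}
By convexity, such an approximation exists for every $D$ in the convex hull of $\pm1$ and the dense dual functions of all positions. (The latter form a symmetric set.)

Now suppose that $h$ has no model $\tilde h$. By the minimax theorem, some $D$ in this convex hull satisfies $\E(h-\tilde h)D>\xi$ for all $\tilde h\colon X\to[0,1]$. Taking $\tilde h=\one[D>0]$ gives $\E(\nu-1)D_+>\xi$. But $g_+$ is uniformly within $\eta$ of a fixed polynomial in $g$. So \ref{Sb} and \eqref{eq:approx} give $\E(\nu-1)D_+=O(\sqrt\eta)+o(1)$. This is a contradiction for small $\eta$.
\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem~\ref{theo:transfer}]
Call an edge of $E[f]$ \emph{bad} if two of its vertices lie in the same part or its image lies outside $E^\circ$. The expected number of bad edges is $O(1/s+1/q)\,q^{kt-c}$. For large $s$, with probability at least $1-\epsilon/2$, there are at most $\epsilon q^{kt-c}/4$ of them. Assume this, and assume that Lemmas~\ref{lemma:spectral} and~\ref{lemma:model} hold with a small $\xi=\xi(M,\epsilon)$.

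For $h\colon Y\to[0,1]$, define
\[
h^{(j)}(x)=\frac{q^n}{|Y_j|}\sum_{y\in Y_j\cap f^{-1}(x)}h(y),\qquad\tilde h=\sum_j\pi_j\tilde h^{(j)},\qquad\pi_j=\frac{|Y_j|}{|Y|},
\]
where $\tilde h^{(j)}$ is the model of $h^{(j)}\leq\nu_j$ given by Lemma~\ref{lemma:model}. Then $|\E h-\E\tilde h|\leq\xi$. Up to an error of at most $\epsilon/4$, the value $\Lambda_{E[f]}(h_1,\dots,h_t)$ equals
\[
\sum_{j_1,\dots,j_t\text{ distinct}}\pi_{j_1}\cdots\pi_{j_t}\,\Lambda\bigl(h_1^{(j_1)},\dots,h_t^{(j_t)}\bigr).
\]
In each term, replace the functions by their models one at a time. Each function, each model, and each difference between the two is twice an admissible function. By Lemma~\ref{lemma:densify}, the sum changes by $O(\xi^{2^{1-t}})+o(1)$. Restoring the tuples with a repeated index now changes it by $O(1/s)$, and the result is $\Lambda(\tilde h_1,\dots,\tilde h_t)=\Lambda_E(\tilde h_1,\dots,\tilde h_t)+o(1)$. The total error is at most $\epsilon$ when $\xi$ is small and $s$ and $q$ are large.
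\end{proof}

\begin{proof}[Proof of Corollary~\ref{corl:alpha}]
Apply Theorem~\ref{theo:transfer} with $\epsilon'$ much smaller than $\epsilon$. Let $I$ be $E[f]$-independent, let $\tilde h$ be the model of $\one_I$, and put $I'=\{\tilde h\geq\epsilon/4\}$. Then $I'$ has density at least $|I|/q^k-\epsilon'-\epsilon/4$, and $\Lambda_E(\one_{I'},\dots,\one_{I'})\leq\epsilon'(4/\epsilon)^t$. By Corollary~\ref{corl:containers}, $I'$ has density at most $\alpha(E)+\epsilon/2$. Hence $\alpha(E[f])\leq\alpha(E)+\epsilon$.

Conversely, the preimage under $f$ of a largest $E$-independent set is independent. By Chebyshev's inequality, it has density $\alpha(E)+o(1)$ with probability $1-o(1)$.
\end{proof}

\section{Further directions}\label{sec:further}

The main problem we leave open is transference in the range $c/(t-1)<k\leq2c/t$. There $E[f]$ has at most about $|Y|^{t/2}$ edges. Below this number, no polynomial-time method is known for certifying that a random constraint satisfaction problem of arity $t$ is far from satisfiable (see \cite{AOW}). Our proof is based on such certificates, so a different idea seems necessary. For definable sets $I$ the problem may be easier.

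We have not shown that the twists in Theorem~\ref{theo:inverse} can be taken to be definable. We expect that they can, after passing to covers of the $X_i$. This should lead to a removal lemma for smooth resonant hypergraphs, and with it to Corollary~\ref{corl:alpha} without the assumption of nonresonance.

Finally, Theorem~\ref{theo:zigzag} does not require nondegeneracy, but the rest of the argument does. Degenerate hypergraphs include those formed by triangles in a complete graph and by four-term progressions, where arbitrary functions of fewer variables and quadratic phases appear as further obstructions. It would be interesting to know how far a classification can be extended to them.

\begin{thebibliography}{RTTV08}
\small
\bibitem[AGK21]{AGK} J. Abascal, V. Guruswami, and P. K. Kothari, \emph{Strongly refuting all semi-random Boolean CSPs}, arXiv:2009.08032.
\bibitem[AOW15]{AOW} S. R. Allen, R. O'Donnell, and D. Witmer, \emph{How to refute a random CSP}, FOCS 2015; arXiv:1505.04383.
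\bibitem[BMS15]{BMS} J. Balogh, R. Morris, and W. Samotij, \emph{Independent sets in hypergraphs}, J. Amer. Math. Soc. \textbf{28} (2015).
\bibitem[BB21]{BB} M. Bays and E. Breuillard, \emph{Projective geometries arising from Elekes--Szab\'o problems}, arXiv:1806.03422.
\bibitem[BDT18]{BDT} A. Bernshteyn, M. Delcourt, and A. Tserunyan, \emph{Independent sets in algebraic hypergraphs}, arXiv:1809.05205.
\bibitem[BKM22]{BKM} A. Bhangale, S. Khot, and D. Minzer, \emph{On approximability of satisfiable $k$-CSPs: I}, STOC 2022, and its sequels.
\bibitem[BC17]{BC} J. Bourgain and M.-C. Chang, \emph{Nonlinear Roth type theorems in finite fields}, Israel J. Math. \textbf{221} (2017).
\bibitem[CDM92]{CDM} Z. Chatzidakis, L. van den Dries, and A. Macintyre, \emph{Definable sets over finite fields}, J. Reine Angew. Math. \textbf{427} (1992).
\bibitem[CPS24]{CPS} A. Chernikov, Y. Peterzil, and S. Starchenko, \emph{Model-theoretic Elekes--Szab\'o for stable and o-minimal hypergraphs}, Duke Math. J. \textbf{173} (2024); arXiv:2104.02235.
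\bibitem[CL22]{CL} A. Chevalier and E. Levi, \emph{An algebraic hypergraph regularity lemma}, arXiv:2204.01158.
\bibitem[CFZ15]{CFZ} D. Conlon, J. Fox, and Y. Zhao, \emph{A relative Szemer\'edi theorem}, Geom. Funct. Anal. \textbf{25} (2015).
\bibitem[CG16]{CG} D. Conlon and W. T. Gowers, \emph{Combinatorial theorems in sparse random sets}, Ann. of Math. \textbf{184} (2016).
\bibitem[DS84]{DS} L. van den Dries and K. Schmidt, \emph{Bounds in the theory of polynomial rings over fields. A nonstandard approach}, Invent. Math. \textbf{76} (1984).
\bibitem[DT17]{DT} M. D\v{z}amonja and I. Toma\v{s}i\'c, \emph{Graphons arising from graphs definable over finite fields}, arXiv:1707.06296.
\bibitem[ES12]{ES} G. Elekes and E. Szab\'o, \emph{How to find groups? (And how to use them in Erd\H{o}s geometry?)}, Combinatorica \textbf{32} (2012).
\bibitem[Gow08]{Gow08} W. T. Gowers, \emph{Quasirandom groups}, Combin. Probab. Comput. \textbf{17} (2008).
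\bibitem[Gow10]{Gow10} W. T. Gowers, \emph{Decompositions, approximate structure, transference, and the Hahn--Banach theorem}, Bull. Lond. Math. Soc. \textbf{42} (2010).
\bibitem[GT08]{GT} B. Green and T. Tao, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. \textbf{167} (2008).
\bibitem[Hru24]{Hru} E. Hrushovski, \emph{Approximate equivalence relations}, arXiv:2406.19513.
\bibitem[LW54]{LW} S. Lang and A. Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. \textbf{76} (1954).
\bibitem[Mar02]{Mar} D. Marker, \emph{Model Theory: An Introduction}, Springer, 2002.
\bibitem[Pel18]{Pel} S. Peluse, \emph{Three-term polynomial progressions in subsets of finite fields}, Israel J. Math. \textbf{228} (2018).
\bibitem[PS13]{PS} A. Pillay and S. Starchenko, \emph{Remarks on Tao's algebraic regularity lemma}, arXiv:1310.7538.
\bibitem[RTTV08]{RTTV} O. Reingold, L. Trevisan, M. Tulsiani, and S. Vadhan, \emph{Dense subsets of pseudorandom sets}, FOCS 2008.
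\bibitem[ST15]{ST} D. Saxton and A. Thomason, \emph{Hypergraph containers}, Invent. Math. \textbf{201} (2015).
\bibitem[Sch16]{Sch} M. Schacht, \emph{Extremal results for random discrete structures}, Ann. of Math. \textbf{184} (2016).
\bibitem[Tao15]{Tao} T. Tao, \emph{Expanding polynomials over finite fields of large characteristic, and a regularity lemma for definable sets}, Contrib. Discrete Math. \textbf{10} (2015); arXiv:1211.2894.
\bibitem[Tro12]{Tro} J. A. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012).
\end{thebibliography}

\end{document}
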